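\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fD}{\mathfrak D}
\newcommand{\dt}{\,\mathrm dt}
\newcommand{\kk}{\langle k\rangle}

\title{Optimal Convergence Rates for Mean Field Control Problems\\ without Convexity or Ellipticity}
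\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the approximation of McKean--Vlasov control problems on the torus by problems with $N$ particles. The control may enter both the drift and the diffusion, the diffusion may degenerate, and the cost need not contain a strictly convex control term. For data that are Lipschitz with respect to a negative Sobolev norm of the measure, we prove that the optimal values differ by $O(N^{-1/2})$ in every dimension. When the particles interact through a smooth, possibly nonconvex cost, the rate improves to $O(N^{-1})$ under a quadratic growth condition in the state, and we show that this condition is generic. An explicit example shows that both rates, and all intermediate ones, are attained.
\end{abstract}

\noindent\textbf{Key words.} mean field control, convergence rate, controlled diffusion coefficient, nonsmooth Hamiltonian, quadratic growth, chaining.

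\smallskip
\noindent\textbf{MSC codes.} 49N80, 93E20, 60H10.

\section{Introduction}\label{S1}

We are concerned with the convergence problem of mean field control. A planner steers $N$ diffusing particles that interact through their empirical measure, and one asks how fast the optimal value approaches that of the limiting McKean--Vlasov problem. Our aim is to determine the rate when neither the noise nor the control cost has a regularizing effect.

Convergence without a rate is known in great generality, including controlled and degenerate diffusion coefficients; see Lacker \cite{Lac} and Djete, Possama\"{\i} and Tan \cite{DPT}. If the limiting value function is smooth, the rate is $N^{-1}$ \cite{GPW}. For nonconvex costs this function is in general not differentiable. In that situation the rate $N^{-1/2}$ is known for finite state spaces \cite{Cec}, and an algebraic rate for diffusions was obtained in \cite{CDJS}. Daudin, Delarue and Jackson \cite{DDJ} proved the rate $N^{-1/2}$ for costs that are Lipschitz and semiconcave in a negative Sobolev norm. Cardaliaguet, Jackson, Mimikos-Stamatopoulos and Souganidis \cite{CJMS} proved the rate $N^{-1}$ on the open dense set where the value function is regular, which was identified in \cite{CS}. The works \cite{CDJS,CJMS,CS,DDJ} assume a constant nondegenerate diffusion and a smooth, strictly convex Hamiltonian. More general equations, with degenerate or common noise, are treated in \cite{BEZ,CDJM,DJS}, with rates that deteriorate with the dimension.

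As far as we know, two questions have remained open. The first is whether a dimension-free rate holds for the general dynamics of \cite{Lac}. The second is whether the rate $N^{-1}$ survives in nonconvex problems without a strictly convex control cost. The simplest instance is a drift confined to the unit ball and free of charge, whose Hamiltonian is $|p|$. Here the regularity theory for the value function used in \cite{CJMS,DDJ} is not available.

We answer both questions. Theorem~\ref{T4.1} gives the rate $N^{-1/2}$ when the drift, the diffusion and the running cost all depend on the control and on the measure. It needs no convexity, semiconcavity or ellipticity. Theorem~\ref{T4.2} gives the rate $N^{-1}$ when the interaction is through the cost and the limit problem has quadratic growth. Theorem~\ref{T5.1} shows that this growth holds for generic costs, and Theorem~\ref{T4.5} shows that the exponents cannot be improved. We work on the torus and without common noise, and we need a larger Sobolev index than \cite{DDJ}. Our genericity statement concerns the cost for a given initial law, whereas that of \cite{CJMS,CS} concerns the initial law.

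The proofs use no equation on the space of measures. They rest on one estimate (Theorem~\ref{T3.1}): a planner who may choose a one-particle cost from a small family after seeing the noise gains only $O(N^{-1/2})$. Several known ideas enter. Anticipation is paid for with martingales, as in information relaxation \cite{BSS}. The martingale parts of two nearby submartingales are compared by means of their increasing parts, as in the stability estimates for reflected backward equations \cite{EK}. Chaining and peeling with a negative offset come from empirical process theory \cite{LRS,vdG}. Measuring growth in the state instead of the control is the usual substitute for a Tikhonov term in the control of partial differential equations; see \cite{Cas}, and \cite{CJ} for its use in bounding an approximation error. The proof of Theorem~\ref{T5.1}(ii) is a continuous version of the isolation argument in \cite{BV}.

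Section~\ref{S2} contains the assumptions and the upper bounds for the particle value. Section~\ref{S3} proves the uniform estimate. The convergence rates and their optimality are established in Section~\ref{S4}, and the genericity of quadratic growth in Section~\ref{S5}. Three auxiliary lemmas are proved in Appendix~\ref{SA}.

Let us formulate the problems. Let $T>0$, let $A$ be a compact metric space, and let $\cP$ be the set of probability measures on $\T=(\R/2\pi\mathbb Z)^d$. Fix $\mu_1,\dots,\mu_N\in\cP$ and put $m_0=\frac1N\sum_i\mu_i$. An admissible system consists of a filtered probability space, an $Nd$-dimensional Brownian motion $(W^1,\dots,W^N)$ for its filtration $(\mathcal F_t)$, independent $\mathcal F_0$-measurable positions $X_0^i$ with laws $\mu_i$, and progressively measurable $A$-valued controls $\alpha^i$. The states solve
\begin{equation}\label{E1.1}
\mathrm dX^i_t=b(t,X^i_t,\alpha^i_t,m^N_t)\dt+\sigma(t,X^i_t,\alpha^i_t,m^N_t)\,\mathrm dW^i_t,\qquad m^N_t=\frac1N\sum_{i=1}^N\delta_{X^i_t}.
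\end{equation}
The particle problem is
\[
(\mathrm P_N)\qquad V_N=\inf J_N,\qquad J_N=\E\big[c^N+\Phi(m^N)\big],\qquad c^N=\frac1N\sum_{i=1}^N\int_0^TL(t,X^i_t,\alpha^i_t,m^N_t)\dt .
\]
The limit problem has one particle with initial law $m_0$:
\[
(\mathrm P)\qquad U=\inf\Big\{\E\int_0^TL(t,X_t,\alpha_t,m_t)\dt+\Phi(m)\Big\},
\]
where $\mathrm dX_t=b(t,X_t,\alpha_t,m_t)\dt+\sigma(t,X_t,\alpha_t,m_t)\,\mathrm dW_t$ and $m_t$ is the law of $X_t$. Both infima run over all probability spaces and controls. The choice $\mu_i=\delta_{x_i}$ gives deterministic initial positions, and $\mu_i=m_0$ gives identically distributed ones.

\section{Assumptions and preliminary results}\label{S2}

Let $(\phi_k)_{k\in\mathbb Z^d}$ be the real trigonometric orthonormal basis of $L^2(\T)$ and put $\kk=(1+|k|^2)^{1/2}$. The norm of $H^r$ is given by $\|f\|_r^2=\sum_k\kk^{2r}\langle\phi_k,f\rangle^2$. Throughout the paper we fix
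\[
s>d+2,\qquad \tfrac d2+2<s_0<s-\tfrac d2 .
\]
Then $H^{s_0}\subset C^2(\T)$, and $\|\cdot\|_{-s}$ metrizes the weak topology of the compact set $\cP$. For random variables $X,X'$ we have
\begin{equation}\label{E2.1}
\|\mathrm{Law}(X)-\mathrm{Law}(X')\|_{-s}\le C\,\E|X-X'|.
\end{equation}
When two solutions are compared, they are lifted to $\R^d$.

Let $\cX$ be the set of continuous flows $m:[0,T]\to\cP$. We identify $m$ with the element $(m,m_T)$ of the Hilbert space
\[
\cH=L^2(0,T;H^{-s})\times H^{-s},\qquad\text{with dual}\quad \cH^*=L^2(0,T;H^s)\times H^s .
\]
The norms of $\cH$ and $\cH^*$ are both written $\|\cdot\|$, and that of $L^2(0,T;H^{-s})$ is written $|\cdot|_2$. The set $\cX$ is bounded and convex in $\cH$, and $\Phi$ is a real function on $\cX$.

The first assumption is always in force.

\begin{assumption}\label{A1}
The functions $b$, $\sigma$ and $L$ are continuous on $[0,T]\times\T\times A\times\cP$, with values in $\R^d$, $\R^{d\times d}$ and $\R$. The functions $b$ and $\sigma$ are Lipschitz in $(x,\rho)\in\T\times\cP$, uniformly in $(t,a)$, where $\cP$ carries the distance $\|\cdot\|_{-s}$.
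\end{assumption}

In view of \eqref{E2.1}, the state equations of $(\mathrm P_N)$ and $(\mathrm P)$ have unique strong solutions. The next two assumptions will be used separately.

\begin{assumption}\label{A2}
The function $L$ is Lipschitz in $(x,\rho)$, uniformly in $(t,a)$, and there is $\Lambda>0$ such that $|\Phi(m)-\Phi(m')|\le\Lambda\|m-m'\|$ on $\cX$.
\end{assumption}

\begin{assumption}\label{A3}
The functions $b$, $\sigma$ and $L$ do not depend on $\rho$. There are $\Lambda>0$ and a $\Lambda$-Lipschitz map $D\Phi:\cX\to\cH^*$ such that
\begin{equation}\label{E2.2}
|\Phi(m')-\Phi(m)-\langle D\Phi(m),m'-m\rangle|\le\tfrac\Lambda2\|m'-m\|^2\qquad\forall m,m'\in\cX .
\end{equation}
\end{assumption}

Both conditions on $\Phi$ hold for $\Phi(m)=\int_0^TF(m_t)\dt+G(m_T)$ if $F$ and $G$ are, for instance, smooth functions of finitely many smooth moments, or interaction energies with smooth kernels of any sign.

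\subsection{Decoupled systems}

It is convenient to regard the measure in the coefficients as a second control.

\begin{definition}\label{D2.4}
Let $\hat A=A\times\cP$. A \emph{decoupled system} is defined like an admissible system, except that particle $i$ has a progressively measurable $\hat A$-valued control $\hat\alpha^i=(\alpha^i,\rho^i)$, and $\rho^i_t$ replaces $m^N_t$ in its equation.
\end{definition}

Every admissible system is a decoupled system with $\rho^i=m^N$. A \emph{test particle} is a decoupled system with one particle and initial law $m_0$. Its flow is $m=(\mathrm{Law}(X_t))_t$.

Let $\mathbb D=C([0,T];\T)\times L^1(0,T;\hat A)$ be the space of paths and controls. For a bounded continuous functional $\cC\in C_b(\mathbb D)$ we define
\[
v(\cC)=\inf\big\{\E\,\cC(X,\hat\alpha):(X,\hat\alpha)\text{ is a test particle}\big\}.
\]
The running cost is the functional $\cL(x,\hat a)=\int_0^TL(t,x_t,\hat a_t)\dt$.

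Put $\cA_t^{\hat a}\phi=b\cdot\nabla\phi+\frac12\operatorname{tr}(\sigma\sigma^\top D^2\phi)$, with coefficients evaluated at $(t,\cdot,\hat a)$. To $(x,\hat a)\in\mathbb D$ we associate the flow $\zeta=\zeta[x,\hat a]$ given by
\[
\langle\phi,\zeta_t\rangle=\phi(x_0)+\int_0^t\cA_r^{\hat a_r}\phi(x_r)\,\mathrm dr .
\]
For a suitable constant $C_1$, all these flows belong to the convex set
\[
\cZ=\Big\{z:[0,T]\to H^{-s_0}\ :\ \|z_t\|_{-s_0}\le C_1,\ \|z_t-z_{t'}\|_{-s_0}\le C_1|t-t'|\Big\}\subset\cH .
\]
For a decoupled system we set
\[
\zeta^N=\frac1N\sum_{i=1}^N\zeta[X^i,\hat\alpha^i]\in\cZ,\qquad \nu^N=m^N-\zeta^N .
\]
Lemma~\ref{LA.1} shows that
\begin{equation}\label{E2.3}
\E\nu^N=0,\qquad \E\|\nu^N\|^2\le C/N .
\end{equation}
In particular, the flow of a test particle is $m=\E\,\zeta[X,\hat\alpha]\in\cZ$.

For $\cC\in C_b(\mathbb D)$, let $K_\cC$ be the closure in $\R\times\cH$ of the set of pairs $(\E\,\cC(X,\hat\alpha),m)$ generated by test particles. This set is convex, because two test particles can be mixed by an $\mathcal F_0$-measurable coin. By the Arzel\`a--Ascoli theorem it is a compact subset of $\R\times(\cX\cap\cZ)$. Moreover,
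\begin{equation}\label{E2.4}
v\big(\cC+\langle g,\zeta\rangle\big)=\min_{(c,m)\in K_\cC}\big(c+\langle g,m\rangle\big)\qquad\forall g\in\cH^* .
\end{equation}
We shall use the minimax theorem \cite{Sion} in the following form. If $K$ is compact and convex, $B$ is convex, and $f$ is continuous on $K\times B$, convex in the first variable and concave in the second, then $\min_K\sup_Bf=\sup_B\min_Kf$.

Finally, we introduce the family of functionals
\begin{equation}\label{E2.5}
\fD=\Big\{(x,a,\rho)\mapsto\lambda|\rho-z|_2+\langle g,\zeta[x,a,\rho]\rangle\ :\ 0\le\lambda\le1,\ z\in\cZ,\ \|g\|\le1\Big\}\subset C_b(\mathbb D).
\end{equation}
It is stable under multiplication by numbers in $[0,1]$, and it is bounded in the supremum norm by a constant $C_0$. By Lemma~\ref{LA.2} there is $\theta\in(1,2)$ such that, for $0<\delta\le C_0$,
\begin{equation}\label{E2.6}
\fD\text{ contains a $\delta$-net for the supremum norm with at most }\exp(C\delta^{-\theta})\text{ elements.}
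\end{equation}

\subsection{Upper bounds for the particle value}

This direction is standard. We include the proof because the laws $\mu_i$ may differ.

\begin{theorem}\label{T2.5}
Under Assumption~\ref{A2} we have $V_N\le U+CN^{-1/2}$. Under Assumption~\ref{A3} we have $V_N\le U+C\Lambda N^{-1}$.
\end{theorem}

\begin{proof}
Let $(X,\alpha,W)$ be admissible for $(\mathrm P)$ under a probability $\Prob$, with flow $m$ and expected running cost $c$. Since $\mu_i\le Nm_0$, we can define the probabilities $\Prob_i=\frac{\mathrm d\mu_i}{\mathrm dm_0}(X_0)\,\Prob$. Their densities are $\mathcal F_0$-measurable, so $W$ is still a Brownian motion under $\Prob_i$, and their average is $\Prob$.

On the product of these spaces we obtain independent triples $(\bar X^i,\alpha^i,W^i)$ that solve \eqref{E1.1} with $m_t$ in place of $m^N_t$. Their averaged running cost has mean $c$, and their empirical flow $\bar m^N$ has mean $m$. Dirac masses are bounded in $H^{-s}$, so independence gives $\E\|\bar m^N_t-m_t\|_{-s}^2\le C/N$ for all $t$.

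Under Assumption~\ref{A3} this system is admissible, and \eqref{E2.2} yields $J_N\le c+\Phi(m)+C\Lambda/N$. Under Assumption~\ref{A2}, let $X^i$ solve \eqref{E1.1} with the same initial positions, controls and noises. By \eqref{E2.1},
\[
\|m^N_t-m_t\|_{-s}\le\frac CN\sum_i|X^i_t-\bar X^i_t|+\|\bar m^N_t-m_t\|_{-s}.
\]
Gronwall's inequality then gives $\frac1N\sum_i\E\sup_t|X^i_t-\bar X^i_t|^2\le C/N$, and hence $J_N\le c+\Phi(m)+CN^{-1/2}$. It remains to take the infimum over $(X,\alpha)$.
\end{proof}

\section{A uniform estimate for decoupled systems}\label{S3}

For a decoupled system with $N$ particles and $\cC\in C_b(\mathbb D)$ we put
\[
\Delta(\cC)=v(\cC)-\frac1N\sum_{i=1}^N\cC(X^i,\hat\alpha^i).
\]
For a fixed functional, $\E\Delta(\cC)\le0$. The next theorem bounds the gain from choosing the functional after the outcome is known. The particles are not independent, since each control may depend on the past of all of them.

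\begin{theorem}\label{T3.1}
There is a constant $C$, depending only on $d$, $s$, $T$ and the suprema of $|b|$ and $|\sigma|$, such that for every decoupled system, every $\cC_0\in C_b(\mathbb D)$ and all $r,\varepsilon>0$,
\begin{align}
\E\sup_{\cD\in\fD}\Delta(\cC_0+r\cD)&\le\frac{Cr}{\sqrt N},\label{E3.1}\\
\E\sup_{r\ge0,\ \cD\in\fD}\big[\Delta(\cC_0+r\cD)-\varepsilon r^2\big]&\le\frac C{\varepsilon N}.\label{E3.2}
\end{align}
\end{theorem}

\begin{proof}
We split the proof into four steps.

\smallskip
\emph{Step I: Dynamic programming.} A progressively measurable control with values in a separable metric space is a limit, in $\mathrm dt\otimes\Prob$-measure, of adapted controls that are constant on the intervals of uniform grids \cite[Lemma~3.2.6]{Kry}. By Assumption~\ref{A1} the corresponding states converge uniformly in probability. The suprema in \eqref{E3.1} and \eqref{E3.2} are lower semicontinuous functions on $\mathbb D^N$ and are bounded below by $-2\|\cC_0\|_\infty$. By Fatou's lemma we may therefore assume that $\hat\alpha^i$ is constant and $\mathcal F_{t_k}$-measurable on $[t_k,t_{k+1})$, where $t_k=kT/n$. No constant below depends on $n$.

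A history at time $t_k$ consists of a path on $[0,t_k]$ and the $k$ actions used so far. Given $\cC$, we define functions $w_k^\cC$ of the history by backward induction. We set $w_n^\cC=\cC$. For $k<n$, $w_k^\cC$ is the minimum over $\hat a\in\hat A$ of the expectation of $w_{k+1}^\cC$ when the history is continued on $[t_k,t_{k+1}]$ with the constant control $\hat a$.

These functions are bounded and continuous, and the minima have Borel selectors. The selectors define a test particle, so $\int w_0^\cC\,\mathrm dm_0\ge v(\cC)$. By induction, $\|w_k^\cC-w_k^{\cC'}\|_\infty\le\|\cC-\cC'\|_\infty$.

Let $Y_k^{i,\cC}$ be $w_k^\cC$ evaluated at the history of particle $i$, and let $Y_{-1}^{i,\cC}=\int w_0^\cC\,\mathrm d\mu_i$. Put $\mathcal G_k=\mathcal F_{t_k}$ for $k\ge0$, and let $\mathcal G_{-1}$ be trivial. Then $(Y_k^{i,\cC})_{k=-1}^n$ is a submartingale for $(\mathcal G_k)$. Given $\mathcal G_k$, the histories of the $N$ particles at step $k+1$ are independent. For $k=-1$ this is the independence of the initial positions. For $k\ge0$ it holds because the controls are frozen and the noises are independent.

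By the Doob decomposition,
\[
S^\cC:=\frac1N\sum_i\big(Y_n^{i,\cC}-Y_{-1}^{i,\cC}\big)=M^\cC+Q^\cC,\qquad Q^\cC=\frac1N\sum_{i,k}\E\big[Y_{k+1}^{i,\cC}-Y_k^{i,\cC}\,\big|\,\mathcal G_k\big].
\]
Every term of $Q^\cC$ is nonnegative, and $\E M^\cC=0$. We also have
\begin{equation}\label{E3.3}
\Delta(\cC)\le-S^\cC,\qquad |S^\cC-S^{\cC'}|\le2\|\cC-\cC'\|_\infty .
\end{equation}

\emph{Step II: Comparison of two functionals.} Let $\|\cC-\cC'\|_\infty\le\delta$, $0<\tau\le\frac12$ and $u\ge0$. We claim that, with probability at least $1-e^{-u}$,
\begin{equation}\label{E3.4}
M^\cC-M^{\cC'}\le\tau\delta+2\tau\big(Q^\cC+Q^{\cC'}\big)+\frac{\delta u}{N\tau}.
\end{equation}
Put $D_k^i=\frac\tau\delta(Y_k^{i,\cC}-Y_k^{i,\cC'})$ and $e_k^i=\E[D_{k+1}^i-D_k^i\,|\,\mathcal G_k]$. Then $|D_k^i|\le\tau$ and
\[
\sum_{i,k}|e_k^i|\le\frac{N\tau}\delta\big(Q^\cC+Q^{\cC'}\big),\qquad \sum_i(D_n^i-D_{-1}^i)-\sum_{i,k}e_k^i=\frac{N\tau}\delta\big(M^\cC-M^{\cC'}\big).
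\]
Conditional independence and the inequality $|(1+D_k^i)^{-1}-1|\le2\tau$ give
\[
\E\Big[\prod_i\frac{1+D_{k+1}^i}{1+D_k^i}\,\Big|\,\mathcal G_k\Big]=\prod_i\Big(1+\frac{e_k^i}{1+D_k^i}\Big)\le\exp\sum_i\big(e_k^i+2\tau|e_k^i|\big).
\]
Iterating over $k$, we obtain
\[
\E\Big[\prod_i\frac{1+D_n^i}{1+D_{-1}^i}\,\exp\Big(-\sum_{i,k}\big(e_k^i+2\tau|e_k^i|\big)\Big)\Big]\le1 .
\]
Since $y-y^2\le\log(1+y)\le y$ for $|y|\le\frac12$, it follows that
\[
\E\exp\Big(\frac{N\tau}\delta\Big[M^\cC-M^{\cC'}-\tau\delta-2\tau\big(Q^\cC+Q^{\cC'}\big)\Big]\Big)\le1 .
\]
Markov's inequality proves the claim.

\smallskip
\emph{Step III: Chaining.} Define
\[
Z_r=\sup_{\cC\in\cC_0+r\fD}\big(M^{\cC_0}-S^\cC\big)^+ .
\]
We show that
\begin{equation}\label{E3.5}
\Prob\Big(Z_r>\frac{Cr(1+u)}{\sqrt N}\Big)\le e^{-u}\qquad\forall u\ge0 .
\end{equation}
Put $\delta_j=C_0r2^{-j}$. By \eqref{E2.6} there are $\delta_j$-nets $\mathfrak N_j$ of $\cC_0+r\fD$ with $\mathfrak N_0=\{\cC_0\}$ and $\log|\mathfrak N_j|\le C2^{\theta j}$. Let $\tau_j=2^{\theta j/2}/\sqrt N$, and let $l\ge0$ be the largest integer with $\sum_{j=1}^l\tau_j\le\frac18$. Its maximality gives $2^{\theta l/2}\ge c\sqrt N$ for some $c>0$, so
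\begin{equation}\label{E3.6}
\delta_l\le CrN^{-1/\theta}\le CrN^{-1/2}.
\end{equation}

For $1\le j\le l$ we apply \eqref{E3.4} to all pairs in $\mathfrak N_{j-1}\times\mathfrak N_j$ at distance at most $3\delta_j$, with the parameters $3\delta_j$, $\tau_j$ and
\[
u_j=\log\big(|\mathfrak N_{j-1}|\,|\mathfrak N_j|\big)+j+u\le C2^{\theta j}+u .
\]
All these inequalities hold on an event of probability at least $1-e^{-u}$, on which we now argue.

Let $\cC\in\cC_0+r\fD$ satisfy $B:=M^{\cC_0}-S^\cC\ge0$. Choose $\cC_j\in\mathfrak N_j$ within distance $\delta_j$ of $\cC$, and put
\[
E_j=M^{\cC_0}-M^{\cC_j},\qquad E^*=\max_{0\le j\le l}E_j\ge0 .
\]
By \eqref{E3.3},
\begin{equation}\label{E3.7}
0\le Q^{\cC_j}=S^{\cC_j}-M^{\cC_j}\le2\delta_j+E_j-B\le2\delta_j+E^* .
\end{equation}
Thus the increasing parts are small along the whole chain. Inserting this bound in \eqref{E3.4}, we get
\[
E_j-E_{j-1}\le15\delta_j\tau_j+4\tau_jE^*+\frac{3\delta_ju_j}{N\tau_j}\le4\tau_jE^*+\frac{Cr(1+u)}{\sqrt N}\,2^{-(1-\theta/2)j}.
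\]
We sum over $j$ and use $\theta<2$ and $\sum_{j\le l}4\tau_j\le\frac12$. This yields $E^*\le Cr(1+u)/\sqrt N$. Finally, \eqref{E3.7} with $j=l$ gives $B\le2\delta_l+E^*$. Together with \eqref{E3.6}, this proves \eqref{E3.5}.

\smallskip
\emph{Step IV: Conclusion.} By \eqref{E3.3}, $\Delta(\cC_0+r\cD)\le-M^{\cC_0}+Z_r$. The first term has mean zero and depends neither on $r$ nor on $\cD$. From \eqref{E3.5} we obtain $\E Z_r^3\le Cr^3N^{-3/2}$, and \eqref{E3.1} follows.

To prove \eqref{E3.2}, put $r_j=2^j/(\varepsilon\sqrt N)$. The function $r\mapsto Z_r$ is nondecreasing, and $(y-y')^+\le y^3/y'^2$ for $y\ge0$ and $y'>0$. Hence
\[
\E\sup_{r\ge0}\big(Z_r-\varepsilon r^2\big)\le\E Z_{r_0}+\sum_{j\ge1}\E\Big(Z_{r_j}-\frac{\varepsilon r_j^2}4\Big)^+\le\frac C{\varepsilon N}+\sum_{j\ge1}\frac C{\varepsilon^2N^{3/2}r_j}\le\frac C{\varepsilon N}.\qedhere
\]
\end{proof}

\section{Error estimates for the particle approximation}\label{S4}

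We first treat the general dynamics, and then the problems that satisfy a growth condition.

\subsection{General dynamics}

\begin{theorem}\label{T4.1}
Under Assumptions~\ref{A1} and~\ref{A2} there is a constant $C$, independent of $N$ and of $\mu_1,\dots,\mu_N$, such that
\[
|V_N-U|\le\frac C{\sqrt N}.
\]
\end{theorem}

\begin{proof}
In view of Theorem~\ref{T2.5}, it suffices to bound $J_N$ from below for an arbitrary admissible system. By Lemma~\ref{LA.3} there is a constant $C_2$ such that every test particle $(X,\alpha,\rho)$ with flow $m$ satisfies
\begin{equation}\label{E4.1}
U\le\E\cL(X,\alpha,\rho)+\Phi(m)+C_2\,\E|\rho-m|_2 .
\end{equation}
Put $R=C_2+\Lambda$. For $z\in\cZ$ let $\cL_z=\cL+R|\rho-z|_2$. The triangle inequality in \eqref{E4.1} and the Lipschitz continuity of $\Phi$ show that, for every $m'\in\cX$,
\begin{equation}\label{E4.2}
U-\Phi(m')-\Lambda\|m'-z\|\le\min_{(c,m)\in K_{\cL_z}}\big(c+R\|m-z\|\big).
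\end{equation}
By the minimax theorem and \eqref{E2.4}, the right-hand side equals
\begin{equation}\label{E4.3}
\sup_{\|g\|\le R}\Big[v\big(\cL_z+\langle g,\zeta\rangle\big)-\langle g,z\rangle\Big].
\end{equation}

These relations are deterministic, so we may apply them at each outcome with $m'=m^N$ and $z=\zeta^N$. The functionals in \eqref{E4.3} belong to $\cL+R\fD$. Since $\rho^i=m^N$, their average over the particles is $c^N+R|\nu^N|_2+\langle g,\zeta^N\rangle$. Therefore
\[
U-\Phi(m^N)-\Lambda\|\nu^N\|\le c^N+R\|\nu^N\|+\sup_{\cD\in\fD}\Delta(\cL+R\cD).
\]
Taking expectations and using \eqref{E2.3} and \eqref{E3.1}, we conclude that $U\le J_N+CN^{-1/2}$.
\end{proof}

\subsection{Problems with a growth condition}

Let Assumption~\ref{A3} hold and write $K=K_\cL$. The control $\rho$ now plays no role, and
\[
U=\min_{(c,m)\in K}\big(c+\Phi(m)\big).
\]
We say that $(\mathrm P)$ has \emph{quadratic growth in the state} if there are $\kappa_0>0$ and $\bar m\in\cX$ such that
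\begin{equation}\label{E4.4}
c+\Phi(m)\ge U+\kappa_0\|m-\bar m\|^2\qquad\forall(c,m)\in K .
\end{equation}
No growth with respect to the control is required, and optimal controls need not be unique. For the values, a weaker condition is enough.

\begin{theorem}\label{T4.2}
Let Assumptions~\ref{A1} and~\ref{A3} hold. Suppose that $\bar g\in\cH^*$, $\kappa>0$ and $\omega\ge0$ satisfy
\begin{equation}\label{E4.5}
c+\Phi(m)\ge U+\kappa\|D\Phi(m)-\bar g\|^2-\omega\qquad\forall(c,m)\in K .
\end{equation}
Then
\[
-\omega-\frac CN\Big(\Lambda+\frac1\kappa\Big)\le V_N-U\le\frac{C\Lambda}N,
\]
where $C$ depends only on $d$, $s$, $T$ and the suprema of $|b|$ and $|\sigma|$.
\end{theorem}

\begin{proof}
The upper bound is contained in Theorem~\ref{T2.5}. Fix an admissible system, put $\varepsilon=\min\{\frac\kappa8,\frac1{16\Lambda}\}$, and define
\[
h(g)=\min_{(c,m)\in K}\big(c+\langle g,m\rangle\big),\qquad
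R_\varepsilon=\sup_{g\in\cH^*}\Big[h(g)-c^N-\langle g,m^N\rangle-\varepsilon\|g-\bar g\|^2\Big].
\]
By \eqref{E2.4} and Young's inequality, the expression in brackets is at most
\[
\Delta\big(\cL+\langle g,\zeta\rangle\big)-\frac\varepsilon2\|g-\bar g\|^2+\frac1{2\varepsilon}\|\nu^N\|^2-\langle\bar g,\nu^N\rangle .
\]
We apply \eqref{E3.2} with $\cC_0=\cL+\langle\bar g,\zeta\rangle$ and $r=\|g-\bar g\|$. Together with \eqref{E2.3}, this gives
\begin{equation}\label{E4.6}
\E R_\varepsilon\le\frac C{\varepsilon N}.
\end{equation}

Now fix an outcome and let $g_0=D\Phi(m^N)$. The minimax theorem yields
\[
\min_{(c,m)\in K}\Big[c+\langle g_0,m-m^N\rangle+\Lambda\|m-m^N\|^2\Big]=\sup_{g\in\cH^*}\Big[h(g)-\langle g,m^N\rangle-\frac{\|g-g_0\|^2}{4\Lambda}\Big].
\]
Since $\varepsilon\|g-\bar g\|^2\le\frac1{4\Lambda}\|g-g_0\|^2+2\varepsilon\|g_0-\bar g\|^2$, the right-hand side is at most $c^N+R_\varepsilon+2\varepsilon\|g_0-\bar g\|^2$. Let $(c,m)$ attain the minimum on the left. From \eqref{E2.2} we obtain
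\[
c+\Phi(m)+\frac\Lambda2\|m-m^N\|^2\le c^N+\Phi(m^N)+R_\varepsilon+2\varepsilon\|g_0-\bar g\|^2 .
\]
Moreover, $\|g_0-\bar g\|^2\le2\|D\Phi(m)-\bar g\|^2+2\Lambda^2\|m-m^N\|^2$. By the choice of $\varepsilon$,
\begin{equation}\label{E4.7}
c+\Phi(m)-\frac\kappa2\|D\Phi(m)-\bar g\|^2+\frac\Lambda4\|m-m^N\|^2\le c^N+\Phi(m^N)+R_\varepsilon .
\end{equation}
By \eqref{E4.5} the left-hand side is at least $U-\omega$. Hence $U-\omega\le c^N+\Phi(m^N)+R_\varepsilon$ at every outcome, and \eqref{E4.6} completes the proof.
\end{proof}

\begin{corollary}\label{C4.3}
Let Assumptions~\ref{A1} and~\ref{A3} hold.

\smallskip
\noindent{\rm(i)} If \eqref{E4.4} holds, then $|V_N-U|\le C/N$, and every admissible system satisfies
\[
\E\|m^N-\bar m\|^2\le C\Big(J_N-V_N+\frac1N\Big).
\]

\noindent{\rm(ii)} Suppose that $c+\Phi(m)\ge U+\kappa_0\|D\Phi(m)-\bar g\|^p$ on $K$, for some $p\ge2$, $\kappa_0>0$ and $\bar g\in\cH^*$. Then $|V_N-U|\le CN^{-p/(2p-2)}$.

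\smallskip
\noindent The constants depend only on $\kappa_0$, $p$, $\Lambda$ and the quantities listed in Theorem~\ref{T4.2}.
\end{corollary}

\begin{proof}
Condition \eqref{E4.4} implies \eqref{E4.5} with $\bar g=D\Phi(\bar m)$, $\kappa=\kappa_0/\Lambda^2$ and $\omega=0$. This gives the first estimate. The left-hand side of \eqref{E4.7} is then at least
\[
U+\frac{\kappa_0}2\|m-\bar m\|^2+\frac\Lambda4\|m-m^N\|^2\ge U+\frac12\min\Big\{\frac{\kappa_0}2,\frac\Lambda4\Big\}\|m^N-\bar m\|^2 .
\]
We take expectations and use \eqref{E4.6} and $V_N\le U+C/N$ to finish the proof of (i).

For $p=2$, statement (ii) is Theorem~\ref{T4.2} with $\omega=0$. For $p>2$ we have $\kappa y^2-\kappa_0y^p\le C\kappa^{p/(p-2)}$ for all $y\ge0$. Thus \eqref{E4.5} holds for every $\kappa>0$ with $\omega=C\kappa^{p/(p-2)}$, and we choose $\kappa=N^{-(p-2)/(2p-2)}$.
\end{proof}

\begin{remark}
Suppose that $\Phi$ is the restriction of a convex function on $\cH$ with $\Lambda$-Lipschitz gradient. Then \eqref{E4.5} holds with $\omega=0$, $\kappa=1/(2\Lambda)$ and $\bar g=D\Phi(\bar m)$ for any optimal flow $\bar m$, by the cocoercivity of the gradient. So the rate $N^{-1}$ of convex problems is a special case.
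\end{remark}

\subsection{Optimality of the rates}

Let $d=2$, $T=2$, $A=[-1,1]$, $b=(a,0)$, $\sigma=\sqrt2\,I$ and $\mu_i=\delta_0$. Put
\[
\Phi(m)=z_1(m)z_2(m),\qquad z_l(m)=\int\sin x_l\,\mathrm dm_T .
\]
For both choices of $L$ below, Assumptions~\ref{A1}--\ref{A3} hold for every $s>4$. The diffusion is constant and nondegenerate.

\begin{theorem}\label{T4.5}
In this example $U=0$, and there is $c>0$ with the following properties for all $N$.

\smallskip
\noindent{\rm(i)} If $L=0$, then $V_N\le-cN^{-1/2}$.

\smallskip
\noindent{\rm(ii)} If $L=|a|^p$ with $p\ge2$, then the hypothesis of Corollary~\ref{C4.3}(ii) holds with this $p$, and $V_N\le-cN^{-p/(2p-2)}$, where $c$ depends on $p$.
\end{theorem}

\begin{proof}
The second coordinate is an uncontrolled Brownian motion started at $0$. Hence $z_2=0$ on $K$, and $U=0$. On $K$ we also have $\|D\Phi(m)\|=C|z_1(m)|$. If $\xi$ is the first coordinate of a test particle, then $y(t)=\E\sin\xi_t$ satisfies $y'=-y+\E[\alpha_t\cos\xi_t]$ and $y(0)=0$. Therefore
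\[
|z_1(m)|\le\E\int_0^2|\alpha_t|\dt\le C\Big(\E\int_0^2|\alpha_t|^p\dt\Big)^{1/p}.
\]
This proves the growth condition in (ii) with $\bar g=0$.

In the particle system, let $Z$ be the average of the sines of the second coordinates at time $1$. It is an average of $N$ independent, bounded, centered variables with a common nondegenerate law. Comparing its second and fourth moments gives $\E|Z|\ge c/\sqrt N$. For $0<\eta\le1$, give every particle the control $0$ on $[0,1]$ and the control $-\eta\operatorname{sign}Z$ on $(1,2]$.

Given the second coordinates, the mean of $z_1(m^N)$ is $-e^{-2}\sin\eta\,\operatorname{sign}Z$. Given $\mathcal F_1$, the mean of $z_2(m^N)$ is $e^{-1}Z$. Consequently,
\[
\E\Phi(m^N)=-e^{-3}\sin\eta\ \E|Z|\le-c\,\eta N^{-1/2}.
\]
For (i) we take $\eta=1$. For (ii) the running cost is at most $\eta^p$, and we take $\eta=\eta_0N^{-1/(2p-2)}$ with $\eta_0$ small.
\end{proof}

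\section{Genericity of the growth condition}\label{S5}

In this section Assumptions~\ref{A1} and~\ref{A3} hold and $m_0$ is fixed. We show that \eqref{E4.4} can be obtained by arbitrarily small perturbations that add no convexity to the problem.

Let $\chi_0=T^{-1/2}$ and $\chi_j(t)=(2/T)^{1/2}\cos(j\pi t/T)$ for $j\ge1$. Since $s>d+2$, we can fix $\beta$ with $d+2<\beta<2s-d-2$. Let $\gamma=(\gamma_{jk})$ be independent standard Gaussian variables, and put
\[
\Xi(t,x)=\sum_{j\ge0,\ k\in\mathbb Z^d}a_{jk}\gamma_{jk}\,\chi_j(t)\phi_k(x),\qquad a_{jk}=(1+j)^{-3/4}\kk^{-\beta}.
\]
The Gaussian processes $\Xi_k=\sum_j(1+j)^{-3/4}\gamma_{jk}\chi_j$ have the same law, and their increments have variance at most $C|t-t'|^{1/2}$. By Kolmogorov's criterion they are continuous, with $\E_\gamma\|\Xi_k\|_\infty\le C$. As $\beta>d+2$, it follows that $\Xi\in C([0,T];C^2(\T))$ almost surely.

\begin{theorem}\label{T5.1}
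{\rm(i)} There is a dense set of $g\in\cH^*$ for which the problem with $\Phi+\langle g,\cdot\rangle$ in place of $\Phi$ has quadratic growth in the state.

\smallskip
\noindent{\rm(ii)} Let $\varepsilon>0$. For almost every $\gamma$, the problem with
\[
L+\varepsilon\Big(b\cdot\nabla\Xi+\tfrac12\operatorname{tr}\big(\sigma\sigma^\top D^2\Xi\big)\Big)
\]
in place of $L$ has quadratic growth in the state. The best constant $\kappa_0$ in \eqref{E4.4} satisfies $\E_\gamma\kappa_0^{-q}\le C_q\varepsilon^{-q}$ for every $q\in(0,1)$.

\smallskip
\noindent In both cases, the perturbed problem with $\mu_i=m_0$ satisfies $\sup_NN|V_N-U|<\infty$.
\end{theorem}

\begin{proof}
The perturbed problems satisfy Assumptions~\ref{A1} and~\ref{A3}, so the last statement follows from Corollary~\ref{C4.3}.

\smallskip
\emph{Proof of {\rm(i)}.} The function $w(g)=\min_K[c+\Phi(m)+\langle g,m\rangle]$ is Lipschitz on $\cH^*$. A continuous real function on a Hilbert space has a proximal subgradient at a dense set of points \cite[Chapter~1, Theorem~3.1]{CLSW}. At such a point $g$ there are $\bar m\in\cH$ and $\varrho>0$ with
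\[
w(g+e)\ge w(g)+\langle e,\bar m\rangle-\varrho\|e\|^2
\]
for all small $e$. Since $w$ is Lipschitz, this holds for all $e$ after increasing $\varrho$. For $(c,m)\in K$ we deduce
\[
c+\Phi(m)+\langle g,m\rangle-w(g)\ge\sup_e\big[\langle e,\bar m-m\rangle-\varrho\|e\|^2\big]=\frac{\|m-\bar m\|^2}{4\varrho}.
\]
Taking for $(c,m)$ a minimizer shows that $\bar m\in\cX$.

\smallskip
\emph{Proof of {\rm(ii)}.} For $(c,m)\in K$ the function $t\mapsto\langle\phi_k,m_t\rangle$ is Lipschitz with constant $C\kk^2$. The numbers
\[
y_{jk}(m)=\int_0^T\chi_j(t)\,\frac{\mathrm d}{\mathrm dt}\langle\phi_k,m_t\rangle\dt
\]
therefore satisfy $\sum_jy_{jk}^2\le C\kk^4$. Integration by parts shows that they are continuous on $K$. By It\^o's formula the perturbed cost is
\[
\mathcal J(c,m)=c+\Phi(m)+\varepsilon\sum_k\sum_ja_{jk}\gamma_{jk}\,y_{jk}(m).
\]
For almost every $\gamma$ the series converges uniformly on $K$, by the Cauchy--Schwarz inequality in $j$ and the condition $\beta>d+2$. Thus the perturbed problem is to minimize the continuous function $\mathcal J$ over $K$. Let $\bar m$ be the flow of a minimizer.

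Fix $(j,k)$ and freeze the other Gaussian variables. As a function of $\xi=\varepsilon a_{jk}\gamma_{jk}$, the minimum $w(\xi)=\min_K\mathcal J$ is concave and $C\kk^2$-Lipschitz. Hence $-w''$ is a nonnegative measure of mass at most $C\kk^2$. Let $\Gamma_{jk}$ be its centered Hardy--Littlewood maximal function at $\xi$. The density of $\xi$ is bounded by $1/(\varepsilon a_{jk})$. The weak type inequality and Fubini's theorem give
\[
\Prob_\gamma(\Gamma_{jk}>u)\le\frac{C\kk^2}{\varepsilon a_{jk}u},\qquad\text{and hence}\qquad \E_\gamma\Gamma_{jk}^q\le C_q\Big(\frac{\kk^2}{\varepsilon a_{jk}}\Big)^q\quad(0<q<1).
\]
Where $\Gamma_{jk}$ is finite, $w$ is differentiable and $w(\xi+e)\ge w(\xi)+w'(\xi)e-\Gamma_{jk}e^2$ for all $e\in\R$. We also have $\mathcal J(c,m)+e\,y_{jk}(m)\ge w(\xi+e)$. Optimizing in $e$ gives
\[
\big(y_{jk}(m)-w'(\xi)\big)^2\le4\Gamma_{jk}\big(\mathcal J(c,m)-\min\nolimits_K\mathcal J\big)\qquad\forall(c,m)\in K .
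\]
In particular $w'(\xi)=y_{jk}(\bar m)$.

The flows $m$ and $\bar m$ agree at $t=0$. Integrating the cosine series of their derivatives, we find
\[
\|m-\bar m\|^2\le C\sum_{j,k}\frac{\big(y_{jk}(m)-y_{jk}(\bar m)\big)^2}{(1+j)^2\kk^{2s}}\le C\,\Sigma\,\big(\mathcal J(c,m)-\min\nolimits_K\mathcal J\big),\qquad \Sigma=\sum_{j,k}\frac{\Gamma_{jk}}{(1+j)^2\kk^{2s}} .
\]
Finally, by the subadditivity of $u\mapsto u^q$,
\[
\E_\gamma\Sigma^q\le C_q\varepsilon^{-q}\sum_{j,k}\Big((1+j)^{-5/4}\kk^{2+\beta-2s}\Big)^q .
\]
Since $2s-\beta-2>d$, the sum is finite for all $q<1$ close to $1$. Smaller values of $q$ follow from Jensen's inequality. Thus $\Sigma<\infty$ almost surely, and $\kappa_0^{-1}\le C\Sigma$.
\end{proof}

Part (i) leaves $L$ unchanged. It applies in particular when $b=a$ ranges over the unit ball and $L=0$, that is, to the Hamiltonian $|p|$.

\appendix
\section{Auxiliary estimates}\label{SA}

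\begin{lemma}\label{LA.1}
Every decoupled system satisfies \eqref{E2.3}.
\end{lemma}

\begin{proof}
By It\^o's formula,
\[
\langle\phi_k,\nu^N_t\rangle=\frac1N\sum_i\int_0^t\nabla\phi_k(X^i_r)\cdot\sigma(r,X^i_r,\hat\alpha^i_r)\,\mathrm dW^i_r .
\]
The $N$ martingales are orthogonal, so this variable has mean zero and variance at most $C\kk^2/N$. It remains to note that $\sum_k\kk^{2-2s}<\infty$.
\end{proof}

\begin{lemma}\label{LA.2}
There is $\theta\in(1,2)$ for which \eqref{E2.6} holds.
\end{lemma}

\begin{proof}
Put $\varrho=s-s_0>d/2$ and choose $\max\{1,d/\varrho\}<\theta'<\theta<2$. Let $\chi_j$ be the cosine basis of Section~\ref{S5}. For $0<\delta<1$, let $\Pi$ be the orthogonal projection of $\cH$ onto the span of the vectors
\[
(\chi_j\phi_k,0)\quad\text{with }(1+j)\kk^\varrho\le\delta^{-1},\qquad\text{and}\qquad(0,\phi_k)\quad\text{with }\kk^\varrho\le\delta^{-1}.
\]
Its rank is at most $2\delta^{-\theta'}\sum_{j,k}(1+j)^{-\theta'}\kk^{-\varrho\theta'}\le C\delta^{-\theta'}$.

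Every $z\in\cZ$ is bounded in $H^1(0,T;H^{-s_0})$. Its coefficients $z_{jk}=\int_0^T\chi_j\langle\phi_k,z_t\rangle\dt$ thus satisfy $\sum_{j,k}(1+j)^2\kk^{-2s_0}z_{jk}^2\le C$. We also have $\|z_T\|_{-s_0}\le C_1$. It follows that $\|z-\Pi z\|\le C\delta$ on $\cZ$.

Since $\zeta[x,\hat a]\in\cZ$, replacing $(z,g)$ by $(\Pi z,\Pi^*g)$ changes a functional in \eqref{E2.5} by at most $C\delta$ in the supremum norm. The modified functionals depend in a Lipschitz way on $(\lambda,\Pi z,\Pi^*g)$, which ranges over a bounded subset of a Euclidean space of dimension at most $C\delta^{-\theta'}$. The usual volume bound covers $\fD$ by at most $(C/\delta)^{C\delta^{-\theta'}}\le\exp(C\delta^{-\theta})$ balls of radius $C\delta$. Choosing one point of $\fD$ in each ball that meets it, and rescaling $\delta$, we obtain \eqref{E2.6}.
\end{proof}

\begin{lemma}\label{LA.3}
Under Assumptions~\ref{A1} and~\ref{A2}, inequality \eqref{E4.1} holds for every test particle, with $C_2$ independent of $m_0$.
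\end{lemma}

\begin{proof}
Let $\tilde X$ solve the state equation of $(\mathrm P)$ with the same $X_0$, $W$ and $\alpha$, and let $\tilde m$ be its flow. Put $e(t)=\E\sup_{r\le t}|\tilde X_r-X_r|$. By \eqref{E2.1},
\[
\|\tilde m_t-\rho_t\|_{-s}\le Ce(t)+\|m_t-\rho_t\|_{-s}.
\]
On an interval $[t,t+h]$ with $h\le1$, the Burkholder--Davis--Gundy inequality with exponent one gives
\[
e(t+h)\le e(t)+C\sqrt h\,e(t+h)+C\,\E|\rho-m|_2 .
\]
We fix $h$ with $C\sqrt h\le\frac12$ and iterate, which yields $e(T)\le C\,\E|\rho-m|_2$. The pair $(\tilde X,\alpha)$ is admissible for $(\mathrm P)$. By Assumption~\ref{A2} and \eqref{E2.1}, its cost exceeds $\E\cL(X,\alpha,\rho)+\Phi(m)$ by at most $Ce(T)+C\,\E|\rho-m|_2$.
\end{proof}

\end{document}
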